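\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\FM}{\mathsf{FM}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Embedding calculus and Frobenius morphisms as homotopy fixed points}
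\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the limit of the $p$-completed Goodwillie--Weiss tower for embeddings of $N$ into a simply connected manifold $M$, in every codimension including zero. It is the space of homotopy fixed points of $\Z/p$ on the completed space of actual embeddings $N\to M\times W$, for a large representation $W$. We deduce geometric descriptions of the equivalence relations detected by the integral tower and by the homotopy Frobenius algebras of Naef and Willwacher. We also find the pro-$p$ Grothendieck--Teichm\"uller group among the homotopy fixed points of a topological Stiefel manifold.
\end{abstract}
\maketitle

\section{Introduction}

Let $N$ and $M$ be smooth manifolds of dimensions $m\le n$, each the interior of a compact manifold. An embedding $N\to M$ sends framed configurations of points in $N$ to framed configurations in $M$, compatibly with collisions and with forgetting points. The space of all homotopy coherent systems of such maps is the limit $T_\infty\Emb(N,M)$ of the Goodwillie--Weiss tower \cite{We,BW13}. If $n-m\ge3$, it is equivalent to the embedding space \cite{GK,GW}.

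In lower codimension the tower is still defined, and it is often computable. For parallelized manifolds Naef and Willwacher \cite{NW} encode the rational configuration spaces of $M$ by a homotopy involutive Frobenius algebra $H_M$ on the cohomology of $M$. A rational point of the framed tower in codimension zero is then a morphism $H_M\to H_N$. For classical long knots the tower detects all rational finite type invariants \cite{Ko}. However, the tower does not converge to the embedding space in general \cite{KK}. For instance, no finite stage distinguishes a Milnor sphere from the standard sphere \cite{KKM}.

This raises the question of what these structures classify. If two embeddings agree in the tower, or induce homotopic morphisms of Frobenius algebras, what does this say about the embeddings themselves?

We answer this question for simply connected $M$. Let $W$ be a representation of a group, without nonzero fixed vectors. If $W$ is large, then $\Emb(N,M\times W)$ lies in the range of convergence, and its fixed point set is $\Emb(N,M)$. We show that, $p$-adically, the tower of $\Emb(N,M)$ computes the \emph{homotopy} fixed points instead.

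The idea of passing between configuration spaces in different dimensions by equivariant localization comes from Khoroshkin and Willwacher \cite{KW}, who apply it to real models of the little disks operads. Completed towers of the kind considered here were studied for long knots by Boavida de Brito and Horel \cite{BH}.

\subsection{Results}
Fix a prime $p$ and let $G=\Z/p$. Let $W$ be a real $G$-representation of dimension $w$ with $W^G=0$. We write $Z^\wedge$ for the Bousfield--Kan $p$-completion of a space $Z$. The completed tower $\widehat T_k\Emb(N,M)$, $k\le\infty$, is obtained by completing the framed configuration spaces of the target, see Section \ref{sec:tower}. For a map $\varphi:N\to M$, a subscript $\varphi$ selects the components lying over the homotopy class of $\varphi$. For the completed tower this class is taken in $[N,M^\wedge]$.

\begin{thm}\label{thm:main}
Suppose that $M$ is simply connected and that $n+w\ge 2m+3$. Let $\varphi:N\to M$ be a map and put $\cE=\Emb(N,M\times W)_\varphi$.
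\begin{enumerate}
\item There is an equivalence
\[
\widehat T_\infty\Emb(N,M)_\varphi\simeq(\cE^\wedge)^{hG},
\]
compatible with the natural maps from $\Emb(N,M)_\varphi=\cE^G$ to both sides.
\item The components of this space are in bijection with the morphisms $H^*_G(\cE;\F_p)\to H^*(BG;\F_p)$ of unstable algebras over the Steenrod algebra that restrict to the identity on $H^*(BG;\F_p)$.
\item The space is nonempty if and only if $H^*(BG;\F_p)\to H^*_G(\cE;\F_p)$ is injective.
\end{enumerate}
\end{thm}

By the last statement, the infinitely many higher obstructions in the completed tower amount to one condition of Borsuk--Ulam type on an ordinary embedding space.

In codimension zero this gives a criterion for two manifolds to have the same $p$-adic configuration module. Let $\mathsf E_M$ be the presheaf $\Emb(-,M)$ on the $\infty$-category of finite disjoint unions of copies of $\R^n$ and smooth embeddings.

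\begin{cor}\label{cor:equiv}
Let $\varphi:N\to M$ be a homotopy equivalence of simply connected $n$-manifolds, with $n\ge3$, and let $w\ge n+3$. Then $\varphi$ is covered by an equivalence $\mathsf E_N^\wedge\simeq\mathsf E_M^\wedge$ if and only if $H^*(BG;\F_p)$ injects into $H^*_G(\Emb(N,M\times W)_\varphi;\F_p)$.
\end{cor}

Next we give two statements without $p$-completions. Consider the vector bundle $\cO(q)^r=\cO(q)^{\oplus r}$ over $\CP^j$. A \emph{family in $M\times\cO(q)^r$} is a continuous family of embeddings
\[
N\longrightarrow M\times\cO(q)^r_b,\qquad b\in\CP^j,
\]
and an \emph{isotopy} is a path of such families. Every embedding $N\to M$ defines a \emph{constant} family, by means of the zero section.

\begin{thm}\label{thm:isotopy}
Suppose that $M$ is simply connected, $n\ge3$, and $n+2r\ge2m+3$. For embeddings $f,g:N\to M$ the following are equivalent.
\begin{enumerate}
\item For every finite $k$, they lie in the same component of $T_k\Emb(N,M)$.
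\item For every $j$, their constant families in $M\times\cO(1)^r$ over $\CP^j$ are isotopic.
\end{enumerate}
\end{thm}

For example, two links in $\R^3$ agree at all finite stages exactly when they are isotopic in the $\R^5$-bundle $\R^3\oplus\cO(1)$ over every complex projective space.

If the degree of the line bundle is allowed to vary, one obtains the relation detected by Frobenius algebras. Let $N$ and $M$ be parallelized and of the same dimension. A framed embedding into $M$ or $M\times W$ is called \emph{$\varphi$-marked} if its projection to $M$ comes with a homotopy to $\varphi$. An \emph{extension of $\varphi^*$} is a point of the homotopy fiber over $\varphi$ of the map
\[
\Map(H_M,H_N)\longrightarrow\Map(N,M_\Q)
\]
that records the underlying morphism of commutative algebras. Each $\varphi$-marked framed embedding $N\to M$ induces such an extension.

\begin{thm}\label{thm:frob}
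Let $N$ and $M$ be parallelized $n$-manifolds, with $n\ge3$ and $M$ simply connected. Let $2r\ge n+3$.
\begin{enumerate}
\item If $\varphi^*$ extends to a morphism $H_M\to H_N$, then for every $j$ there are $q\ge1$ and a $\varphi$-marked framed family in $M\times\cO(q)^r$ over $\CP^j$.
\item Two $\varphi$-marked framed embeddings $N\to M$ induce homotopic extensions of $\varphi^*$ if and only if, for every $j$, there is $q\ge1$ such that their constant families in $M\times\cO(q)^r$ over $\CP^j$ are isotopic as $\varphi$-marked framed families.
\end{enumerate}
\end{thm}

Finally, there is a local version for the little disks operads $E_n$. Let $V^{\mathrm{top}}_{d,m}$ be the topological Stiefel manifold, that is, the space of locally flat embeddings $\R^m\to\R^d$. It is equivalent to the derived mapping space $\Map(E_m,E_d)$ if $d-m\ge3$ and $d\ge5$ \cite{BW24}, and this fails in general in lower codimension \cite{KK}. The following replacement holds in all codimensions.

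\begin{thm}\label{thm:operads}
Let $1\le m\le n$ and $n+w\ge\max(m+3,5)$. Then
\[
\Map(E_m,E_n^\wedge)\simeq\big((V^{\mathrm{top}}_{n+w,m})^\wedge\big)^{hG}.
\]
For $m=n=2$ the components form a monoid whose group of units is the pro-$p$ Grothendieck--Teichm\"uller group $\mathrm{GT}_p$.
\end{thm}

The last assertion uses Horel's computation of the automorphisms of $E_2^\wedge$ \cite{Ho}.

\begin{rem}
The two deep inputs to our proofs are the convergence theorem of embedding calculus and the Sullivan conjecture with Lannes' refinements. For targets that are not simply connected we obtain only a statement about towers, Proposition \ref{prop:sullivan}. In Theorem \ref{thm:isotopy} we give no bound on the $j$ needed to detect a given stage. Corollary \ref{cor:equiv} concerns framed configuration spaces. It does not settle the conjectured homotopy invariance of the unframed ones, for which we refer to \cite{Id}.
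\end{rem}

\subsection*{Structure of the paper}
Section \ref{sec:background} collects the results that we quote and treats the completion of finite stages. Theorem \ref{thm:main} and Corollary \ref{cor:equiv} are proved in Section \ref{sec:main}. Sections \ref{sec:families}, \ref{sec:frob} and \ref{sec:operads} contain the proofs of Theorems \ref{thm:isotopy}, \ref{thm:frob} and \ref{thm:operads}.

\section{Background and notation}\label{sec:background}
All limits, colimits, fibers and mapping spaces are derived. A nilpotent space is of \emph{finite type} if its homotopy groups are finitely generated. The letter $L$ stands for either $p$-completion or rationalization, and $\Lambda$ for $\Z_p$ or $\Q$ accordingly.

\subsection{The tower}\label{sec:tower}
Let $\cD_k(N)$, $k\le\infty$, be the poset of open subsets of $N$ diffeomorphic to a finite disjoint union of at most $k$ copies of $\R^m$. A \emph{diagram} is a contravariant functor $X$ from $\cD_\infty(N)$ to spaces such that $X(\emptyset)$ is contractible and inclusions that are bijective on components go to equivalences. We put
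\[
T_kX=\lim_{U\in\cD_k(N)}X(U),\qquad\text{so that}\qquad T_\infty X=\lim_kT_kX.
\]
For a manifold $P$ let $X_P(U)=\Emb(U,P)$. By definition,
\[
T_k\Emb(N,P)=T_kX_P,\qquad \widehat T_k\Emb(N,P)=T_k(X_P^\wedge).
\]
If $U$ has $k$ components, then taking derivatives at their centers identifies $X_P(U)$ with the space of $k$ distinct points of $P$, each with an $m$-frame. The map to the diagram $U\mapsto\Map(U,P)$ induces maps $T_k(LX_P)\to\Map(N,LP)$ for $k\ge1$.

We use the following facts, in which $d=\dim P\ge3$.
\begin{enumerate}
\item[(W1)] Let $X$ be a diagram. The fiber of $T_kX\to T_{k-1}X$ through a point of $T_kX$ is a space of sections over a finite CW pair of dimension at most $km$. The fibers of the relevant fibration are the total fibers of the $k$-cubes $U'\mapsto X(U')$, where $U$ has $k$ components and $U'$ runs through the unions of components of $U$. This description is natural in $X$ \cite[Sections 8 and 9]{We}.
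\item[(W2)] For $X=X_P$ and $k\ge2$, these total fibers are $(k-1)(d-2)$-connected \cite{GW}.
\item[(W3)] If $d-m\ge3$, the connectivity of $\Emb(N,P)\to T_kX_P$ tends to infinity with $k$ \cite{GK,GW}.
\end{enumerate}

Suppose that $N$ is parallelized and that $P$ carries a field of $m$-frames. A \emph{framed embedding} is an embedding together with a homotopy from its derivative to this field. The resulting diagram $Y_P(U)=\Emb^{\mathrm{fr}}(U,P)$ has values $\Conf_k(P)$, and $T_1Y_P\simeq\Map(N,P)$. The framed embedding space and its tower are pulled back from the unframed ones along $T_1Y_P\to T_1X_P$, see \cite{Ab}. Hence (W2) and (W3) also hold for $Y_P$.

\subsection{Completing a finite stage}
The next lemma is the version for diagrams of standard facts about mapping spaces. Its second part is Sullivan's Hasse principle \cite{Su}.

\begin{lemma}\label{lem:arith}
Let $X$ be a diagram of connected simple spaces of finite type, and let $k<\infty$.
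\begin{enumerate}
\item Each component $Z$ of $T_kX$ is nilpotent of finite type, and the component of $T_k(LX)$ to which it maps is $LZ$.
\item The map $\pi_0T_kX\to\prod_p\pi_0T_k(X^\wedge_p)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Since the spaces are simple, $A_s=\pi_sX$ is a functor to finitely generated abelian groups. Write $H^i(A_s)$ for its derived limits over $\cD_k(N)$. Apply (W1) to Eilenberg--MacLane diagrams of large degree. This builds the groups $H^i(A_s)$ from finitely many values of $A_s$, through finitely many long exact sequences. Thus they are finitely generated, they vanish for $i>k(m+1)$, and
\begin{equation}\label{equ:flat}
H^i(A_s)\otimes\Lambda\cong H^i(A_s\otimes\Lambda).
\end{equation}

We may assume that $T_kX$ is nonempty, so that $X$ is pointed over $\cD_k(N)$. The Postnikov tower of $X$ is principal, again by simplicity. Setting $Z_s=T_k(P_sX)$, we obtain fiber sequences
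\[
Z_s\longrightarrow Z_{s-1}\longrightarrow K_s=T_kK(A_s,s+1).
\]
Here $K_s$ is an infinite loop space with $\pi_iK_s=H^{s+1-i}(A_s)$, so its connectivity tends to infinity with $s$. There is a compatible tower for $LX$, with $A_s$ replaced by $A_s\otimes\Lambda$. It therefore suffices to prove both claims for each $Z_s$, which we do by induction on $s$.

The components of $Z_s$ are nilpotent of finite type because the fibration $Z_s\to Z_{s-1}$ is principal. The functor $L$ is exact on finitely generated nilpotent groups. So the first claim follows from \eqref{equ:flat} and the five lemma.

For the second claim, suppose that $x,y\in Z_s$ agree at every prime. By induction they lie over the same component of $Z_{s-1}$. The components of $Z_s$ over that component form the finitely generated abelian group
\[
C=\operatorname{coker}\big(\pi_1(Z_{s-1},x)\to\pi_1K_s\big),
\]
with $x$ corresponding to zero. By the first claim, the corresponding group for the $p$-completed diagram is $C\otimes\Z_p$. The map $C\to\prod_pC\otimes\Z_p$ is injective, so $y$ also corresponds to zero.
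\end{proof}

\subsection{The Sullivan conjecture}
We quote three theorems. Cohomology has coefficients in $\F_p$ here, and $V$ denotes an elementary abelian $p$-group.
\begin{enumerate}
\item[(S1)] For a finite $G$-CW complex $Z$, the natural map $(Z^G)^\wedge\to(Z^\wedge)^{hG}$ is an equivalence. This is the generalized Sullivan conjecture, due to Miller, Carlsson and Lannes \cite{Mi,Ca,La}.
\item[(S2)] If $Z$ is connected and its cohomology is finite in each degree, then $[BV,Z^\wedge]$ is naturally in bijection with the set of morphisms of unstable algebras $H^*(Z)\to H^*(BV)$ \cite[Th\'eor\`eme 3.1.1]{La}.
\item[(S3)] An element of an unstable algebra $K$ is nilpotent if it is killed by all morphisms of unstable algebras $K\to H^*(BV)$, for all $V$ \cite{HLS}.
\end{enumerate}

\section{The proof of Theorem \ref{thm:main}}\label{sec:main}
Throughout this section, $P=M\times W$ and $d=n+w$.

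\subsection{Homotopy fixed points of the tower}
\begin{prop}\label{prop:sullivan}
For arbitrary $M$ and $w$, and for all $k\le\infty$, the inclusion $M\subset P$ induces an equivalence
\[
\widehat T_k\Emb(N,M)\xrightarrow{\ \simeq\ }\big(\widehat T_k\Emb(N,P)\big)^{hG}.
\]
\end{prop}
\begin{proof}
Let $U$ have $l$ components. Let $Z$ be the $G$-manifold of $l$ distinct points of $P$ with $m$-frames. The derivative map $X_P(U)\to Z$ is equivariant and is a weak equivalence. Since $W^G=0$, on fixed points it is the derivative map for $X_M(U)$, which is a weak equivalence as well.

The manifold $P$ is the interior of a compact $G$-polyhedron. Hence $\Conf_l(P)$ is the complement of an invariant subpolyhedron in a compact $G$-polyhedron, and it has the $G$-homotopy type of a finite $G$-complex. After orthonormalizing the frames, $Z$ is a smooth $G$-bundle over $\Conf_l(P)$ with compact fibers. So $Z$ also has the $G$-homotopy type of a finite $G$-complex.

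By (S1), the natural map $X_M(U)^\wedge\to(X_P(U)^\wedge)^{hG}$ is an equivalence. The proposition follows by taking the limit over $U$, which commutes with homotopy fixed points.
\end{proof}

\subsection{The completed embedding space}
We state the next lemma for both choices of $L$, and also for framed embeddings, since we need it again in Section \ref{sec:frob}. In the framed case $M$ is parallelized, $m=n$, and $P$ carries the frame field coming from $M$.

\begin{lemma}\label{lem:stable}
Let $M$ be simply connected and $d\ge2m+3$. Then $\Emb(N,P)_\varphi$ is connected and nilpotent of finite type, and there is an equivalence
\[
L\big(\Emb(N,P)_\varphi\big)\simeq T_\infty(LX_P)_\varphi,
\]
equivariant for the orthogonal group of $W$. The fibers over $\varphi$ of $\Emb(N,P)\to\Map(N,M)$ and of $T_\infty(LX_P)\to\Map(N,LM)$ are simply connected. The same holds for framed embeddings and $Y_P$.
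\end{lemma}
\begin{proof}
By general position there is an embedding $N\to P$ in the class of $\varphi$, which we take as base point. It can be framed in the framed case, since the Stiefel manifold of $m$-frames in $\R^d$ is $(d-m-1)$-connected.

All values of $X_P$ are simply connected of finite type. Consider the iterated fibers of a cube as in (W1). The fiber in one direction is the space of $m$-frames in $P$ with finitely many points removed, which is simply connected. The total fibers in two or more directions are simply connected by (W2), applied to such a punctured manifold. By the fiber lemma \cite[II.5.1]{BK}, $L$ commutes with forming all these fibers. Thus (W2) holds for $LX_P$ too.

By (W1), for $k\ge2$ the $k$-th layers of the towers of $X_P$ and $LX_P$ have connectivity at least
\[
(k-1)(d-2)-km\ \ge\ (k-2)m+k-1.
\]
This number is at least one and tends to infinity. The fiber of $T_1X_P\to\Map(N,M)$ is a space of sections of a Stiefel bundle over $N$, so it is $(d-2m-1)$-connected. The same holds for $LX_P$, and in the framed case these fibers are contractible.

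It follows that $(T_kX_P)_\varphi$ and $T_k(LX_P)_\varphi$ are connected, and that their fibers over $\varphi$ are simply connected. By Lemma \ref{lem:arith} the first space is nilpotent of finite type, and the second is obtained from it by applying $L$. Both towers stabilize in each degree, so these statements pass to $k=\infty$. By (W3) the limit of the first tower is $\Emb(N,P)_\varphi$. The map from this space to $T_\infty(LX_P)_\varphi$ is equivariant, and hence so is the induced equivalence.
\end{proof}

Now restrict the equivalence of Proposition \ref{prop:sullivan} to the components over $\varphi$ and apply Lemma \ref{lem:stable}. This proves the first statement of Theorem \ref{thm:main}.

\subsection{The set of components}
The $p$-group $G$ acts nilpotently on $H_*(\cE;\F_p)$. So the fiber lemma identifies $(\cE_{hG})^\wedge$ with $(\cE^\wedge)_{hG}$ over $BG$. Consequently $(\cE^\wedge)^{hG}$ is the fiber over the identity of
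\[
\Map\big(BG,(\cE_{hG})^\wedge\big)\longrightarrow\Map(BG,BG).
\]
Every loop at the identity lifts to a loop at any given section, by precomposition. Hence the components of this fiber are exactly the classes in $[BG,(\cE_{hG})^\wedge]$ that lie over the identity. The algebra $K=H^*_G(\cE;\F_p)$ is finite in each degree by Lemma \ref{lem:stable}. Thus (S2) gives the second statement of Theorem \ref{thm:main}.

If a retraction $K\to H^*(BG)$ exists, then $H^*(BG)\to K$ is injective. Conversely, suppose that this map is injective. Then the generator $u\in H^2(BG)$ is not nilpotent in $K$. By (S3) there is a morphism $K\to H^*(BV)$ that does not kill $u$. Its restriction to $H^*(BG)$ is induced by a homomorphism $V\to G$. This homomorphism is nonzero, so it has a section $G\to V$. The composite
\[
K\to H^*(BV)\to H^*(BG)
\]
is the required retraction. This completes the proof of Theorem \ref{thm:main}. \hfill\qed

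\subsection{Proof of Corollary \ref{cor:equiv}}
The presheaf $\mathsf E_N$ is the colimit of the representable presheaves $\mathsf E_U$, $U\in\cD_\infty(N)$, see \cite{BW13}. Hence
\[
\widehat T_\infty\Emb(N,M)\simeq\Map(\mathsf E_N,\mathsf E_M^\wedge).
\]
Each component of a value of $\mathsf E_N$ or $\mathsf E_M$ is a principal $\mathrm{SO}(n)^k$-bundle over a simply connected space. Its fundamental group thus comes from a connected group acting on it, so it is a simple space. In particular the space above is also $\Map(\mathsf E_N^\wedge,\mathsf E_M^\wedge)$. By Theorem \ref{thm:main}, it remains to show that every map $\alpha:\mathsf E_N^\wedge\to\mathsf E_M^\wedge$ over $\varphi$ is an equivalence. We use induction on the number of disks.

On one disk, $\alpha$ is an $\mathrm O(n)$-equivariant map of completed frame bundles $\Fr(N)^\wedge\to\Fr(M)^\wedge$ over $\varphi^\wedge$. By equivariance its restriction to a fiber is homotopic to a translation of $\mathrm O(n)^\wedge$. So it is an equivalence.

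For the step from $k$ to $k+1$ disks, let $U$ be a union of $k$ disks and let $e:U\to N$ be an embedding. The point $\alpha(e)$ can be joined to an embedding $e':U\to M$, and this makes $\alpha$ a map of presheaves under $\mathsf E_U$. To a presheaf $F$ under $\mathsf E_U$ associate the arrow
\[
\operatorname{fib}\big(F(U\sqcup\R^n)\to F(U)\big)\longrightarrow F(\R^n).
\]
Let $S\subset U$ be the set of centers. Applying this construction to $\mathsf E_U\to\mathsf E_N^\wedge\to\mathsf E_M^\wedge$ gives
\[
\begin{array}{ccccc}
\Fr(U\setminus S)&\longrightarrow&\Fr(N\setminus eS)^\wedge&\longrightarrow&\Fr(M\setminus e'S)^\wedge\\
\downarrow&&\downarrow&&\downarrow\\
\Fr(U)&\longrightarrow&\Fr(N)^\wedge&\xrightarrow{\ \simeq\ }&\Fr(M)^\wedge.
\end{array}
\]
The left square and the outer rectangle are pushouts in mod $p$ homology, by excision. The Mayer--Vietoris sequences show that the upper right arrow is a mod $p$ homology equivalence. Its source and target are $p$-complete, so it is an equivalence. This arrow is the map on fibers over the value on $k$ disks, so the induction step is complete. \hfill\qed

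\section{Families over projective spaces and proof of Theorem \ref{thm:isotopy}}\label{sec:families}

Let $S^1$ act on $W=\C^r$ by scalar multiplication, and regard $G$ as a subgroup of $S^1$. We keep the hypotheses and notation of Theorem \ref{thm:main}. For an $S^1$-space $Z$ let $\Gamma_j(Z)$ be the space of sections of the Borel fibration over $\CP^j\subset BS^1$. Then $\Gamma_j(\cE)$ is the space of families in $M\times\cO(1)^r$ over $\CP^j$ whose members are homotopic to $\varphi$.

\begin{lemma}\label{lem:families}
\leavevmode
\begin{enumerate}
\item For every $j$ there are a finite $k$ and a map $\pi_0T_k\Emb(N,M)_\varphi\to\pi_0\Gamma_j(\cE)$ that sends the class of each embedding to the class of its constant family.
\item If $\Gamma_j(\cE)$ is nonempty for every $j$, then $(\cE^\wedge)^{hG}$ is nonempty. If two embeddings $N\to M$ lie in the same component of $\Gamma_j(\cE)$ for every $j$, then they lie in the same component of $(\cE^\wedge)^{hG}$.
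\end{enumerate}
\end{lemma}
\begin{proof}
By (W3) we can choose $k$ such that $\cE\to(T_kX_P)_\varphi$ is $(2j+1)$-connected. This map then induces a bijection on $\pi_0\Gamma_j$. The map $T_kX_M\to T_kX_P$ is $S^1$-invariant, so it lifts to $\Gamma_j(T_kX_P)$. Together these give the map in the first statement.

For the second statement, let $Z_j$ be the $j$-th Postnikov truncation of the $j$-th stage of the Bousfield--Kan tower of $\cE$. These spaces form a tower of $G$-spaces with limit $\cE^\wedge$. They have finite homotopy groups, since $\cE$ is connected and of finite type. Let $B_j$ be the space of sections of the Borel fibration of $Z_j$ over the lens space $S^{2j+1}/G\subset BG$. Then $\lim_jB_j=(\cE^\wedge)^{hG}$, and each $B_j$ has finitely many components and finite homotopy groups.

Pullback along $S^{2j+1}/G\to\CP^j$ maps $\Gamma_j(\cE)$ to $B_j$. A tower of nonempty spaces, each with finitely many components, has nonempty limit. Apply this to the spaces $B_j$, and to the spaces of paths in $B_j$ between the two constant sections.
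\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isotopy}]
Either condition implies that $f$ and $g$ are homotopic, so we may take $\varphi=f$. The first condition implies the second by Lemma \ref{lem:families}(1).

Assume the second condition. By Lemma \ref{lem:families}(2) and Theorem \ref{thm:main}, $f$ and $g$ lie in the same component of $\widehat T_\infty\Emb(N,M)$, for every prime $p$. Completion does not change the set of components of a space. So $f|_U$ and $g|_U$ lie in the same component $X(U)$ of $\Emb(U,M)$, for every $U$. These components form a diagram $X$, and $f$ and $g$ agree in $\pi_0T_k(X^\wedge_p)$ for all $k$ and $p$.

The configuration spaces of $M$ are simply connected, because $n\ge3$. If $m\le n-2$, then so is $X(U)$. If $m\ge n-1$, then $X(U)$ is a principal bundle over a configuration space with structure group a power of $\mathrm{SO}(n)$. In both cases $X(U)$ is simple and of finite type. Lemma \ref{lem:arith}(2) now shows that $f$ and $g$ agree in $\pi_0T_kX$, and hence in $\pi_0T_k\Emb(N,M)$.
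\end{proof}

\begin{ex}
Let $\Sigma$ be an exotic sphere of dimension $n=4i-1\ge7$ that bounds a parallelizable manifold, and let $2r\ge n+3$. By \cite[Theorem A]{KKM}, the truncated presheaves of $\Sigma$ and $S^n$ are equivalent at every finite stage. There are only two homotopy classes of homotopy equivalences $\Sigma\to S^n$. So for one of them, say $\varphi$, all $T_k\Emb(\Sigma,S^n)_\varphi$ are nonempty.

By Lemma \ref{lem:families}, over every $\CP^j$ there is a family of embeddings of $\Sigma$ in $S^n\times\cO(1)^r$, each a homotopy equivalence. Moreover, $(\cE^\wedge)^{hG}$ is nonempty. But $\cE^G$ is empty, since an embedding $\Sigma\to S^n$ would be a diffeomorphism. Thus the conclusion of (S1) fails for embedding spaces.
\end{ex}

\section{Frobenius morphisms and proof of Theorem \ref{thm:frob}}\label{sec:frob}
We now assume the hypotheses of Theorem \ref{thm:frob}, and put $P=M\times\C^r$.

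\subsection{The mapping space}
Fix a formality equivalence for the Fulton--MacPherson operad $\FM_n$. By \cite[Corollaries 2 and 3]{NW}, $H_M$ is the image of the Hopf comodule $\Omega_\sharp(\FM_M)$ under an equivalence of $\infty$-categories. By the Sullivan adjunction for right modules \cite{FTW,Wi}, $\Map(H_M,H_N)$ is therefore the space of right $\FM_n$-module maps from $\FM_N$ to the aritywise rationalization of $\FM_M$.

The module $\FM_N$ is the colimit of the modules $\FM_U$. If $U$ has $k$ components, then $\FM_U$ corepresents evaluation in arity $k$. Hence
\begin{equation}\label{equ:frobmap}
\Map(H_M,H_N)\simeq T_\infty\big((Y_M)_\Q\big),
\end{equation}
compatibly with the maps from $\Emb^{\mathrm{fr}}(N,M)$ and to $\Map(N,M_\Q)$.

Let $\cF$ be the fiber of this space over $\varphi$, that is, the space of extensions of $\varphi^*$. Let $\cM$ be the $S^1$-space of $\varphi$-marked framed embeddings $N\to P$. By Lemma \ref{lem:stable} and the five lemma, $\cM$ is simply connected of finite type, and $\cM_\Q$ is the fiber of $T_\infty((Y_P)_\Q)$ over $\varphi$. The $S^1$-invariant map $Y_M\to Y_P$ thus induces a map
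\[
\iota:\cF\longrightarrow(\cM_\Q)^{hS^1}.
\]

\subsection{Rational localization}
There is no rational analog of (S1), and we use the Borel localization theorem in its place. Let $R=\Q[u,u^{-1}]$ with $|u|=2$. We work with $\Z$-graded dg commutative $\Q$-algebras. The following is an instance of the descent argument of Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW}.

\begin{lemma}\label{lem:descent}
For every dg commutative algebra $B$, the map $\pi_0\Map(B,\Q)\to\pi_0\Map(B,R)$ is injective.
\end{lemma}
\begin{proof}
Let $x,y:B\to\Q$ become homotopic over $R$. Let $C$ be the Harrison Lie coalgebra of the augmentation ideal of $x$. For a dg commutative algebra $S$, the convolution dg Lie algebra $\Hom(C,S)$ has a complete filtration $F^1\supset F^2\supset\cdots$ by weight. The set $\pi_0\Map(B,S)$ is its set of Maurer--Cartan elements modulo gauge equivalence, and $x$ corresponds to $0$ \cite{LM}.

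Let $R'\subset R$ be the span of the powers $u^i$ with $i\ne0$. As a filtered complex,
\[
\Hom(C,R)=\fg\oplus\fg',\qquad \fg=\Hom(C,\Q),\quad \fg'=\Hom(C,R').
\]
By successive approximation along the filtration, every gauge transformation can be written as $e^ae^b$ with $a\in\fg$ and $b\in\fg'$ of degree zero. Thus $y=e^ae^b\cdot0$ for such $a$ and $b$, and
\[
z:=e^{-a}\cdot y=e^b\cdot0=-db-\tfrac12[b,db]-\cdots
\]
lies in $\fg$. If $db\in F^s$, then $z\equiv-db$ modulo $F^{s+1}$. Since $z\in\fg$ and $db\in\fg'$, this forces $db\in F^{s+1}$. Therefore $db=0$ and $z=0$, so $y=e^a\cdot0$ in $\fg$.
\end{proof}

\begin{prop}\label{prop:iota}
The map $\iota$ is injective on components.
\end{prop}
\begin{proof}
Write $\Omega(-)$ for Sullivan's polynomial forms, and identify $\Omega(BS^1)$ with $\Q[u]$. The action of $S^1$ on the manifold $\Conf_k(P)$ is free outside the fixed set $\Conf_k(M)$. By Borel localization, restriction is therefore an equivalence of $R$-algebras
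\[
\Omega\big(Y_P(U)_{hS^1}\big)[u^{-1}]\xrightarrow{\ \simeq\ }\Omega\big(Y_M(U)\big)\otimes R.
\]
A homotopy fixed point of $Y_P(U)_\Q$ induces a morphism of $\Q[u]$-algebras $\Omega(Y_P(U)_{hS^1})\to\Q[u]$. Inverting $u$, we obtain a map
\[
\big(Y_P(U)_\Q\big)^{hS^1}\longrightarrow\Map\big(\Omega(Y_M(U)),R\big),
\]
natural in $U$. Its restriction to $Y_M(U)_\Q=\Map(\Omega(Y_M(U)),\Q)$ is induced by $\Q\to R$. The same construction applies to $\Map(U,M)$ with the trivial action, compatibly with the projections.

Now put
\[
B=\Big(\colim_U\Omega(Y_M(U))\Big)\otimes_{\colim_U\Omega(\Map(U,M))}\Q,
\]
where the colimits are formed in dg commutative algebras and the augmentation is given by $\varphi$. By \eqref{equ:frobmap} we have $\cF\simeq\Map(B,\Q)$. Taking limits over $U$, and then fibers over $\varphi$, gives maps
\[
\Map(B,\Q)\xrightarrow{\ \iota\ }(\cM_\Q)^{hS^1}\longrightarrow\Map(B,R)
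\]
whose composite is induced by $\Q\to R$. The claim follows from Lemma \ref{lem:descent}.
\end{proof}

\subsection{Clearing denominators}
Let $\psi_q:\CP^j\to\CP^j$ raise the homogeneous coordinates to the $q$-th power. It pulls $\cO(1)$ back to $\cO(q)$, and it acts on $H^{2i}$ as multiplication by $q^i$.

\begin{lemma}\label{lem:power}
Let $Z\to\CP^j$ be a fibration whose fiber is connected, simple and of finite type. Its fiberwise rationalization has a section if and only if $\psi_q^*Z$ has a section for some $q\ge1$.
\end{lemma}
\begin{proof}
The map $\psi_q$ is a rational homology equivalence. So it induces an equivalence on spaces of sections of the fiberwise rationalization, which proves the ``if'' part.

Conversely, let $\sigma$ be a rational section. We go up the fiberwise Postnikov tower $\{Z_s\}$, pulling everything back along maps $\psi_q$ as needed. Suppose that we have a section of $Z_{s-1}$ and a rational homotopy from it to the image of $\sigma$. Let $A$ be the $s$-th homotopy group of the fiber.

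The obstruction to lifting the section lies in $H^{s+1}(\CP^j;A)$ and vanishes rationally. It is thus a torsion class, and it vanishes after a pullback. Choose a lift. It differs from the image of $\sigma$ by a class in $H^s(\CP^j;A\otimes\Q)$. Since $s\ge1$, this class comes from $H^s(\CP^j;A)$ after a further pullback. Correcting the lift by such a preimage completes the induction step. Finally, a section of $Z_{2j}$ lifts to $Z$ for dimension reasons.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
A $\varphi$-marked framed family in $M\times\cO(q)^r$ is a section of the pullback along $\psi_q$ of the Borel fibration of $\cM$. If $\cF$ is nonempty, then so is $(\cM_\Q)^{hS^1}$. The first statement thus follows from Lemma \ref{lem:power}.

For the second statement, let $f,g\in\cM^{S^1}$ be the two embeddings. Let $\Pi$ be the $S^1$-space of paths from $f$ to $g$ in $\cM$. It is connected, simple and of finite type, and $\Pi_\Q$ is the corresponding path space in $\cM_\Q$. By Lemma \ref{lem:power}, the isotopy condition in the theorem holds if and only if $\Gamma_j(\Pi_\Q)$ is nonempty for every $j$. By Proposition \ref{prop:iota}, $f$ and $g$ induce homotopic extensions if and only if
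\[
(\Pi_\Q)^{hS^1}=\lim_j\Gamma_j(\Pi_\Q)
\]
is nonempty.

It remains to see that this limit is nonempty if all its terms are. The set $\pi_0\Gamma_j(\Pi_\Q)$ is then a torsor under $\pi_1(\Gamma_j(\cM_\Q),f)$, which is a uniquely divisible nilpotent group of finite rank. The images in this group of the later groups form a descending chain of divisible subgroups, and such a chain stabilizes. The images of the later torsors are nested orbits of these subgroups, so they stabilize too. Hence $\lim_j\pi_0\Gamma_j(\Pi_\Q)$ is nonempty, and so is the limit of the spaces.
\end{proof}

\section{Little disks operads and proof of Theorem \ref{thm:operads}}\label{sec:operads}

We regard operads as dendroidal Segal spaces. Completion preserves finite products, so it can be applied objectwise. Put $d=n+w$ and let $G$ act on $E_d$ through its action on $\R^n\oplus W$. The fixed suboperad is $E_n$. The values of the dendroidal space $E_d$ are $G$-equivalent to products of configuration spaces of $\R^n\oplus W$. Thus (S1) gives $E_n^\wedge\simeq(E_d^\wedge)^{hG}$, and hence
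\begin{equation}\label{equ:operad}
\Map(E_m,E_n^\wedge)\simeq\Map(E_m,E_d^\wedge)^{hG}.
\end{equation}

\begin{lemma}\label{lem:operad}
If $d-m\ge3$, then $\Map(E_m,E_d^\wedge)$ is the $p$-completion of $\Map(E_m,E_d)$.
\end{lemma}
\begin{proof}
Let $Q$ be an operad with $Q(0)$ and $Q(1)$ contractible. By G\"oppl and Weiss \cite{GoW}, $\Map(E_m,Q)$ is the limit of a tower that is natural in $Q$ and starts with a point. Its $k$-th layer, $k\ge2$, is a space of sections over $\FM_m(k)/S_k$ that are prescribed on the boundary. The fibers of the relevant fibration are those of
\[
Q(k)\longrightarrow\lim_{S\subsetneq\{1,\dots,k\}}Q(S).
\]
For $Q=E_d$ these fibers are $(k-1)(d-2)$-connected and of finite type. For $Q=E_d^\wedge$ they are the completions of the former, as in the proof of Lemma \ref{lem:stable}.

The base is a compact manifold of dimension $(k-1)m-1$. So both layers are $((k-1)(d-m-2)+1)$-connected, and by induction over the cells of the base the second is the completion of the first. The layers are simply connected and their connectivity tends to infinity, so the lemma follows.
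\end{proof}

For $d-m\ge3$ and $d\ge5$, Boavida de Brito and Weiss provide equivalences
\[
V^{\mathrm{top}}_{d,m}\xrightarrow{\ \simeq\ }\Map_{\mathsf{Fin}}\big(\mathsf{con}(\R^m),\mathsf{con}(\R^d)\big)\simeq\Map(E_m,E_d),
\]
where $\mathsf{con}$ denotes the configuration category, see \cite[Theorem 1.1]{BW24} and \cite{BW18}. Both are $\mathrm O(d)$-equivariant. Indeed, the first is given by functoriality of $\mathsf{con}$. The second is induced by a functor on operads, together with an identification of its value on $E_d$ with $\mathsf{con}(\R^d)$ that uses only the Euclidean structure. Combining this with \eqref{equ:operad} and Lemma \ref{lem:operad} proves the first assertion of Theorem \ref{thm:operads}.

Finally, let $m=n=2$. The values of the dendroidal space $E_2$ are classifying spaces $B\Gamma$ of products of pure braid groups. Their completions are the classifying spaces $B\widehat\Gamma$ of the pro-$p$ completions, regarded as discrete groups \cite{Ho}. By a theorem of Serre, every homomorphism from a finitely generated pro-$p$ group to a pro-$p$ group is continuous. Hence
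\[
\Map(B\widehat\Gamma,B\widehat\Gamma')\longrightarrow\Map(B\Gamma,B\widehat\Gamma')
\]
is an equivalence for any two such groups. Mapping spaces of dendroidal spaces are limits of mapping spaces between their values. It follows that
\[
\Map(E_2^\wedge,E_2^\wedge)\simeq\Map(E_2,E_2^\wedge).
\]
The components of the left side form a monoid under composition. Its units are the homotopy classes of automorphisms of $E_2^\wedge$, and these form the group $\mathrm{GT}_p$ by the main theorem of \cite{Ho}. \hfill\qed

\begin{thebibliography}{CPRW}
\bibitem[Ab]{Ab} S. Abramyan, \emph{Embedding calculus for parallelized manifolds}, arXiv:2504.05587.
\bibitem[BH]{BH} P. Boavida de Brito and G. Horel, \emph{Galois symmetries of knot spaces}, Compos. Math. 157 (2021).
\bibitem[BW13]{BW13} P. Boavida de Brito and M. Weiss, \emph{Manifold calculus and homotopy sheaves}, Homology Homotopy Appl. 15 (2013).
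\bibitem[BW18]{BW18} P. Boavida de Brito and M. Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. 11 (2018).
\bibitem[BW24]{BW24} P. Boavida de Brito and M. Weiss, \emph{The torus trick for configuration categories}, arXiv:2401.00799.
\bibitem[BK]{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.
\bibitem[CPRW]{CPRW} R. Campos, D. Petersen, D. Robert-Nicoud and F. Wierstra, \emph{Lie, associative and commutative quasi-isomorphism}, Acta Math. 233 (2024).
\bibitem[Ca]{Ca} G. Carlsson, \emph{Equivariant stable homotopy and Sullivan's conjecture}, Invent. Math. 103 (1991).
\bibitem[FTW]{FTW} B. Fresse, V. Turchin and T. Willwacher, \emph{On the rational homotopy type of embedding spaces of manifolds in $\R^n$}, arXiv:2008.08146.
\bibitem[GK]{GK} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).
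\bibitem[GW]{GW} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).
\bibitem[G\"oW]{GoW} F. G\"oppl and M. Weiss, \emph{A spectral sequence for spaces of maps between operads}, Algebr. Geom. Topol. 24 (2024).
\bibitem[HLS]{HLS} H.-W. Henn, J. Lannes and L. Schwartz, \emph{The categories of unstable modules and unstable algebras over the Steenrod algebra modulo nilpotent objects}, Amer. J. Math. 115 (1993).
\bibitem[Ho]{Ho} G. Horel, \emph{Automorphisms of the little disks operad with torsion coefficients}, arXiv:1612.03420.
\bibitem[Id]{Id} N. Idrissi, \emph{Homotopy invariance of configuration spaces I: Highly connected manifolds}, arXiv:2612.11876.
\bibitem[KW]{KW} A. Khoroshkin and T. Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.
\bibitem[Ko]{Ko} D. Kosanovi\'c, \emph{Embedding calculus and grope cobordism of knots}, Adv. Math. 451 (2024).
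\bibitem[KK]{KK} M. Krannich and A. Kupers, \emph{The Disc-structure space}, Forum Math. Pi 12 (2024).
\bibitem[KKM]{KKM} M. Krannich, A. Kupers and F. Mezher, \emph{Framed configuration spaces and exotic spheres}, arXiv:2509.19074.
\bibitem[La]{La} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992).
\bibitem[LM]{LM} A. Lazarev and M. Markl, \emph{Disconnected rational homotopy theory}, Adv. Math. 283 (2015).
\bibitem[Mi]{Mi} H. Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. 120 (1984).
\bibitem[NW]{NW} F. Naef and T. Willwacher, \emph{Homotopy Frobenius structures on the cohomology of a manifold}, arXiv:2606.28466.
\bibitem[Su]{Su} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974).
\bibitem[We]{We} M. Weiss, \emph{Embeddings from the point of view of immersion theory I}, Geom. Topol. 3 (1999).
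\bibitem[Wi]{Wi} T. Willwacher, \emph{Models for configuration spaces of points via obstruction theory I}, arXiv:2302.07369.
\end{thebibliography}
\end{document}
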